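\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dir}{\mathrm{dir}}
\newcommand{\yes}{\mathcal{YES}}
\newcommand{\no}{\mathcal{NO}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}

\title{Quadratic thresholds are exponentially harder than\\ linear thresholds for monotone circuits}
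\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{quadratic threshold function} is a Boolean function that outputs 1 exactly when some polynomial of degree two is non-negative. We construct a monotone quadratic threshold function on $n$ variables, with integer coefficients of magnitude $O(n^2)$, that requires monotone circuits of size $2^{n^{\Omega(1)}}$. The lower bound places no restriction on depth, and it holds on average and for monotone real circuits. Degree two is optimal, since monotone linear threshold functions have monotone circuits of polynomial size.

Our function has a depth-2 majority circuit of polynomial size. Chen, Oliveira and Servedio (STOC'17) showed that removing the negations from such a circuit can cost an exponential blowup if the depth must remain constant. We show that the blowup can be exponential at every depth. To our knowledge, the simplest function for which such a gap had been published is computable in logarithmic space and is not known to be in $\mathsf{NC}^1$.

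We also give a cubic polynomial that is non-decreasing on $[0,1]^n$ and has a threshold of exponential monotone complexity, whereas all thresholds of non-decreasing quadratics are easy. As a corollary we strengthen a theorem of Mikulincer and Reichman: some monotone function that is easily approximated by a neural network with one hidden layer requires monotone networks of exponential size, whatever their depth and activations.
\end{abstract}

\section{Introduction.}

\begin{quote}
\emph{``Can you do Subtraction? Take nine from eight.''}

\emph{``Nine from eight I can't, you know,'' Alice replied very readily: ``but---''}

\emph{``She can't do Subtraction,'' said the White Queen.}

\hfill --- Lewis Carroll, \emph{Through the Looking Glass}
\end{quote}

\noindent{\bf Negations in threshold circuits.}
A function $f\colon\{0,1\}^n\to\{0,1\}$ is a \emph{threshold function of degree $d$} if $f(z)=\one[q(z)\ge0]$ for a real polynomial $q$ of degree at most $d$. It is \emph{monotone} if changing an input bit from 0 to 1 never changes the output from 1 to 0. The polynomial itself may have negative coefficients, and it need not be monotone.

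Every linear threshold function has a depth-2 majority circuit of polynomial size \cite{GHR,GK}. The known constructions use negations even when the function is monotone, and Goldmann and Karpinski \cite{GK} asked whether this can be avoided. Chen, Oliveira and Servedio \cite{COS} proved that in constant depth it cannot. They exhibited monotone linear threshold functions that need size $2^{\Omega(n^{1/d})}$ in monotone majority circuits of depth $d$. Their function becomes easy once the depth may grow, because Beimel and Weinreb \cite{BW} showed that every linear threshold function with non-negative weights has a monotone $\mathsf{AND}/\mathsf{OR}$ circuit of size $\poly(n)$. This leaves open whether the negations in a depth-2 majority circuit for a monotone function can always be traded for depth.

\medskip\noindent{\bf Easy functions that are hard for monotone circuits.}
A long line of work asks how simple a function can be while still requiring large monotone circuits. Razborov \cite{Raz85} proved a quasipolynomial lower bound for perfect matching, and Tardos \cite{Tar} obtained an exponential bound for a function in $\mathsf{P}$. G\"o\"os, Kamath, Robere and Sokolov \cite{GKRS} did the same in $\mathsf{NC}^2$; see \cite{CFMSY} for a quantitative improvement. Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov \cite{CGRSS} proved exponential bounds for perfect matching and for a function in logarithmic space. In constant depth, padding arguments give quasipolynomial bounds for functions in $\mathsf{AC}^0[\oplus]$ \cite{CO} and in $\mathsf{AC}^0$ \cite{CGRSS}. We know of no published exponential bound for a function in $\mathsf{TC}^0$ or $\mathsf{NC}^1$, and of no super-polynomial one for a function with small depth-2 majority circuits.

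\medskip\noindent{\bf This work: Quadratic thresholds versus monotone circuits of any depth.}
We show that the exponential gap appears at the first level above a single linear threshold gate. One threshold of a quadratic polynomial with small coefficients is enough.

\subsection{Our Results.}

Our lower bounds hold for \emph{monotone real circuits} \cite{Pud,HC}. The input nodes of such a circuit are variables or constants. Each gate computes an arbitrary function $\R^2\to\R$ that is non-decreasing in both arguments, and the output must be Boolean on Boolean inputs. The size is the number of gates. This model simulates, with linear overhead in the number of wires, all circuits made of $\mathsf{AND}$, $\mathsf{OR}$, majority and non-negatively weighted threshold gates of unbounded fan-in.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there is a quadratic polynomial $q$ in $n$ variables, constructible in time $\poly(n)$ and with integer coefficients of magnitude $O(n^2)$, such that:
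\begin{enumerate}
\item[(i)] The function $f(z)=\one[q(z)\ge 0]$ is monotone on $\{0,1\}^n$.
\item[(ii)] There are distributions $\yes$ on $f^{-1}(1)$ and $\no$ on $f^{-1}(0)$ such that every monotone real circuit $F$ of size at most $2^{n^{1/1000}}$ satisfies
\begin{equation}\label{eq:adv}
\Pr_{\bz\sim\yes}\big[F(\bz)=1\big]+\Pr_{\bz\sim\no}\big[F(\bz)=0\big]\le 1+n^{-1/100}.
\end{equation}
In particular, no such circuit computes $f$.
\end{enumerate}
\end{theorem}

\begin{remark}
The function $f$ is a majority of polynomially many $\mathsf{AND}$s of at most two variables, some of them negated. So it has a depth-2 majority circuit of polynomial size. Neither the degree nor the depth can be lowered. A monotone linear threshold function does not depend on its variables of negative weight, and hence it has small monotone circuits by \cite{BW}.
\end{remark}

\begin{remark}
The exponent $1/1000$ has not been optimized. For small fixed depth the bound of \cite{COS} is quantitatively stronger, and it concerns a linear threshold function. Our function counts, so Theorem~\ref{thm:main} does not address the question in \cite{CGRSS} of an exponential lower bound for a function in $\mathsf{AC}^0$.
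\end{remark}

In Theorem~\ref{thm:main} only the sign of the polynomial is monotone. If the polynomial itself is required to be non-decreasing, then the jump from easy to hard occurs exactly one degree later.

\begin{theorem}\label{thm:cubic}
\begin{enumerate}
\item[(i)] If $q$ is a quadratic polynomial that is non-decreasing on $\{0,1\}^n$, then for every $\theta$ the function $\one[q(z)\ge\theta]$ has a monotone $\mathsf{AND}/\mathsf{OR}$ circuit of size $\poly(n)$.
\item[(ii)] For every sufficiently large $n$ there is an explicit multilinear polynomial $r$ of degree at most three, with integer coefficients of magnitude $\poly(n)$, that is non-decreasing on $[0,1]^n$ and such that for some $\theta$ the Boolean function $\one[r(z)\ge\theta]$ has no monotone real circuit of size $2^{n^{1/1000}}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:cubic} has a consequence for neural networks. A \emph{monotone network} is an acyclic network in which every neuron applies a non-decreasing activation function to an affine form with non-negative weights. The following separation is known for the threshold activation.

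\begin{theorem*}[Mikulincer--Reichman \cite{MR}]
There is a monotone function $h\colon[0,1]^n\to\R$ that can be approximated to any fixed accuracy by a threshold network with $\poly(n)$ neurons, while every monotone threshold network with error less than $1/2$ has $2^{n^{\Omega(1)}}$ neurons.
\end{theorem*}

Their $h$ is the multilinear extension of Tardos's function, and their upper bound places no limit on depth. We replace $h$ by a cubic polynomial, use a single hidden layer in the upper bound, and allow arbitrary activations in the lower bound.

\begin{theorem}\label{thm:nets}
The polynomial $r$ of Theorem~\ref{thm:cubic} satisfies:
\begin{enumerate}
\item[(i)] For every $\varepsilon\in(0,1)$, some threshold network with one hidden layer and $\poly(n,1/\varepsilon)$ neurons is within $\varepsilon$ of $r$ everywhere on $[0,1]^n$.
\item[(ii)] Every monotone network whose error with respect to $r$ is less than $1/2$ at all points of $\{0,1\}^n$ has more than $2^{n^{1/1000}}$ neurons.
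\end{enumerate}
\end{theorem}

\subsection{Related Work and Our Techniques.}

Our polynomial counts well-separated tokens in a bipartite expander of large girth, whose two sides we call \emph{points} and \emph{lines}. Near a token the graph is a tree. If we orient the edges of this tree toward the token, then the token is the only sink, so the number of tokens is the sum of $1-\text{outdegree}$ over the vertices near tokens. With one variable for each orientation and one for each ``near'', this sum is quadratic. The encoding is chosen so that sliding a token from a point to an incident line only turns variables on. We prove that small monotone circuits cannot distinguish $k+1$ tokens on points from $k$ tokens on lines.

The count is a form of Euler characteristic, which Minsky and Papert \cite{MP} observed to have low degree. To obtain a function that is monotone on all inputs, we accept every input that contains a locally contradictory pattern. Kuperberg \cite{Kup} used this device in his simplification of the Ajtai--Gurevich counterexample \cite{AG} to Lyndon's theorem.

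For the lower bound we consider pairs of inputs in which every line carries one of the points, so that exactly one point is left over. In the spirit of Karchmer and Wigderson \cite{KW}, we attach to every gate a short communication protocol that finds this point whenever the gate is larger on the first input than on the second. Passing through a gate doubles the cost of the protocol. Our key lemma halves the cost again, at the price of discarding an exponentially small fraction of the inputs.

Discarding a few inputs at each gate goes back to Razborov's method of approximations, and our use of it follows the dag-like lifting theorem of Garg, G\"o\"os, Kamath and Sokolov \cite{GGKS}. Their proof fixes coordinates of only one player, because the other has an exponentially larger alphabet. Our problem is symmetric, and a coordinate fixed by either player can force the other to fix more. Two-sided fixing appears in tree-like lifting \cite{GLMWZ,CFKMP}. The additional ingredient we need is a bound on the discarded inputs that survives any number of alternations (Lemma~\ref{lem:waste}). Lemma~\ref{lem:partition} is the density-restoring partition of G\"o\"os, Pitassi and Watson \cite{GPW}, with a median split added to handle real gates. Lemma~\ref{lem:hard} combines the polynomial method for communication \cite{Raz03} with a comparison between one solution and two, as in critical block sensitivity \cite{HN}.

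\medskip\noindent{\bf Notation and Organization.}
We write $[m]=\{1,\dots,m\}$, use boldface for random variables, and take $\log$ to base 2. For a string $x$ and an index set $I$, $x_I$ is the restriction of $x$ to $I$. Protocols are deterministic, their output is determined by the transcript, and their \emph{cost} is the maximum number of bits sent. Sections~\ref{sec:lower}, \ref{sec:cubic} and \ref{sec:nets} prove Theorems~\ref{thm:main}, \ref{thm:cubic} and \ref{thm:nets}, respectively.

\section{The Lower Bound: Proof of Theorem~\ref{thm:main}.}\label{sec:lower}

Throughout, $n$ is sufficiently large and $k=\lfloor n^{1/470}\rfloor$. Sections~\ref{sec:function} and \ref{sec:dist} define the function and the two distributions. Section~\ref{sec:hard} proves a communication lower bound on ``spread'' sets of inputs, and Section~\ref{sec:strategy} shows how a player can reach a spread set by revealing few coordinates. We combine the two in Section~\ref{sec:key} and finish the proof in Section~\ref{sec:finish}.

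\subsection{The Function.}\label{sec:function}

Choose primes $a,b\equiv1\pmod 4$ with $k^{15}\le a\le2k^{15}$ and $a^{10}\le b\le2a^{10}$. Lubotzky, Phillips and Sarnak \cite{LPS} construct a connected $(a+1)$-regular graph of girth at least $2\log_ab\ge20$ whose eigenvalues other than $\pm(a+1)$ have magnitude at most $2\sqrt a$. It is either bipartite with $b(b^2-1)$ vertices or non-bipartite with $b(b^2-1)/2$ vertices. In the second case we pass to its bipartite double cover. This gives the following.

\begin{fact}\label{fact:graph}
In time $\poly(k)$ one can construct a $D$-regular bipartite graph with sides $P$ and $L$ of size $N$, where $D=\Theta(k^{15})$ and $N=\Theta(k^{450})$, such that the girth is at least $20$ and the second singular value of the biadjacency matrix is at most $2\sqrt D$.
\end{fact}

We call the elements of $P$ \emph{points} and those of $L$ \emph{lines}. We write $p\sim\ell$, and say that $p$ \emph{lies on} $\ell$, if they are adjacent. The variables of our function are
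\[
A_p\quad(p\in P),\qquad B_\ell,\ C_\ell\quad(\ell\in L),\qquad M_{p\ell},\ S_{p\ell},\ T_{p\ell}\quad(p\sim\ell).
\]
There are $3N+3ND\le n$ of them, and we add dummy variables to make exactly $n$. Their intended meaning is given in Table~\ref{tab:regions} below.

The following pairs of variables are called \emph{conflicts}:
\begin{enumerate}
\item[(E1)] $S_{p\ell}$ and $S_{p\ell'}$, for $\ell\ne\ell'$;
\item[(E2)] $M_{p\ell}$ and $M_{p'\ell}$, and also $M_{p\ell}$ and $T_{p'\ell}$, for $p\ne p'$;
\item[(E3)] $B_\ell$ and $C_\ell$;
\item[(E4)] $A_p$ and $C_\ell$, and also $A_p$ and $M_{p'\ell}$, for $p,p'\sim\ell$ (possibly $p=p'$).
\end{enumerate}
We also have two kinds of monotone \emph{clauses}:
\[
\text{(C1)}\quad S_{p\ell}\vee T_{p\ell},\qquad\qquad\text{(C2)}\quad B_\ell\vee C_\ell\vee\bigvee_{p\sim\ell}M_{p\ell}.
\]
An input is \emph{valid} if it satisfies all clauses and no conflict has both of its variables equal to 1. Define three quadratic polynomials:
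\begin{align*}
\Phi&=\sum_{\text{conflicts }\{u,v\}}uv,\\
\Psi&=\sum_{p\sim\ell}(1-S_{p\ell})(1-T_{p\ell})+\sum_{\ell}(1-B_\ell-C_\ell)\Big(1-\sum_{p\sim\ell}M_{p\ell}\Big),\\
Q&=\sum_pA_p\Big(1-\sum_{\ell\sim p}S_{p\ell}\Big)+\sum_\ell B_\ell\Big(1-\sum_{p\sim\ell}(1-S_{p\ell})\Big).
\end{align*}
If $\Phi(z)=0$, then by (E2) and (E3) the value $\Psi(z)$ is the number of clauses that $z$ violates. Thus $z$ is valid if and only if $\Phi(z)=\Psi(z)=0$. On $\{0,1\}^n$ we have $|Q|,|\Psi|\le2ND\le n$.

\begin{lemma}\label{lem:Qmono}
If $z$ and $z'$ are valid and $z'$ is obtained from $z$ by changing one variable from $0$ to $1$, then $Q(z')\ge Q(z)$.
\end{lemma}
\begin{proof}
Only three kinds of variables occur in $Q$.

If the variable is $A_p$, then $Q$ changes by $1-\sum_{\ell\sim p}S_{p\ell}$, which is non-negative by (E1).

If it is $S_{p\ell}$, then $Q$ changes by $B_\ell-A_p$. When $A_p=1$, (E4) forces $C_\ell$ and every $M_{p'\ell}$ to be 0, so $B_\ell=1$ by (C2).

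If it is $B_\ell$, then $Q$ changes by $1-\sum_{p\sim\ell}(1-S_{p\ell})$. By (E3) applied to $z'$ we have $C_\ell=0$. By (C2) applied to $z$, some $M_{p\ell}$ is then 1. For every other $p'\sim\ell$, (E2) gives $T_{p'\ell}=0$ and (C1) gives $S_{p'\ell}=1$. So the sum is at most 1.
\end{proof}

Let $\omega=4n$, and define
\[
q=Q-(k+1)-\omega\Psi+\omega^2\Phi,\qquad f(z)=\one[q(z)\ge0].
\]
The coefficients of $q$ are integers of magnitude $O(n^2)$. By the bounds on $|Q|$ and $|\Psi|$,
\begin{equation}\label{eq:f}
f(z)=1\quad\Longleftrightarrow\quad\Phi(z)\ge1,\ \text{ or }\ z\text{ is valid and }Q(z)\ge k+1.
\end{equation}

\begin{lemma}\label{lem:fmono}
The function $f$ is monotone.
\end{lemma}
\begin{proof}
Let $f(z)=1$, and let $z'$ be obtained by changing one variable from 0 to 1. If $\Phi(z')\ge1$, then $f(z')=1$. Otherwise $\Phi(z)=0$ too, so $z$ is valid and $Q(z)\ge k+1$. The clauses are monotone, so $z'$ is valid, and Lemma~\ref{lem:Qmono} gives $Q(z')\ge k+1$.
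\end{proof}

\subsection{The Pair of Distributions.}\label{sec:dist}

Every ball of radius 9 in the graph is a tree. For $1\le\dist(v,t)\le9$, let $\dir_v(t)$ be the neighbor of $v$ on the shortest path to $t$. Table~\ref{tab:regions} gives each variable a type and a \emph{region}, which is a set of vertices $t$.

\begin{table}[h]
\centering
\begin{tabular}{cll}
\hline
Variable&Type&Region\\\hline
$A_p$&positive&$\dist(p,t)\le1$\\
$B_\ell$&positive&$\dist(\ell,t)\le4$\\
$M_{p\ell}$&positive&$4\le\dist(\ell,t)\le6$ and $\dir_\ell(t)=p$\\
$S_{p\ell}$&positive&$t=\ell$, or $1\le\dist(\ell,t)\le8$ and $\dir_\ell(t)\ne p$\\
$C_\ell$&negative&$\dist(\ell,t)\le5$\\
$T_{p\ell}$&negative&$1\le\dist(\ell,t)\le7$ and $\dir_\ell(t)\ne p$\\\hline
\end{tabular}
\caption{The regions of the variables.}\label{tab:regions}
\end{table}

A tuple of vertices, called \emph{tokens}, is \emph{separated} if any two of them are at distance at least 20. A ball of radius 9 then contains at most one token. The \emph{encoding} $e(x)\in\{0,1\}^n$ of a separated tuple $x$ is defined as follows. A positive variable is 1 if and only if its region contains a token. A negative variable is 1 if and only if its region contains no token. Dummy variables are 0.

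\begin{lemma}\label{lem:count}
If $x$ is separated, then $e(x)$ is valid and $Q(e(x))$ is the number of tokens.
\end{lemma}
\begin{proof}
A vertex $t$ in the region of $S_{p\ell}$ has $\dist(p,t)\le9$ and $\dir_p(t)=\ell$. So the two regions in (E1) are disjoint and lie in a common ball of radius 9, and they cannot both contain a token. The same holds for the pairs $M_{p\ell},M_{p'\ell}$ and $A_p,M_{p'\ell}$. In every other conflict, the region of the positive variable is contained in that of the negative one. Hence $\Phi=0$.

The region of $T_{p\ell}$ is contained in that of $S_{p\ell}$, which gives (C1). The region of $C_\ell$ is covered by those of $B_\ell$ and the $M_{p\ell}$, which gives (C2).

Suppose $A_p=1$, because of a token $t$. If $t=p$, then every $S_{p\ell}$ is 0. If $t$ is a line $\ell\sim p$, then $S_{p\ell}=1$ and $S_{p\ell'}=0$ for $\ell'\neq\ell$. Now suppose $B_\ell=1$, because of a token $t$. If $t=\ell$, then every $S_{p\ell}$ is 1. Otherwise $S_{p\ell}=0$ exactly for $p=\dir_\ell(t)$. So the term of $Q$ indexed by a vertex is 1 if the vertex is a token, and 0 if it is not.
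\end{proof}

Let $\cX\subseteq P^{k+1}$ and $\cY\subseteq L^k$ be the sets of separated tuples. A vertex is within distance 18 of at most $D^{18}$ vertices on its own side, and $(k+1)^2D^{18}/N=o(1)$. Therefore
\begin{equation}\label{eq:half}
|\cX|\ge N^{k+1}/2\qquad\text{and}\qquad|\cY|\ge N^k/2.
\end{equation}
Let $\yes$ be the distribution of $e(\bx)$ for uniform $\bx\in\cX$, and let $\no$ be that of $e(\by)$ for uniform $\by\in\cY$. By Lemma~\ref{lem:count} and (\ref{eq:f}), they are supported on $f^{-1}(1)$ and $f^{-1}(0)$, respectively.

From now on Alice holds $x\in\cX$ and Bob holds $y\in\cY$. By separation, each point of $x$ lies on at most one line of $y$, and each line of $y$ carries at most one point of $x$. An index $i$ is \emph{uncovered} if $x_i$ lies on no line of $y$. The pair $(x,y)$ is \emph{critical} if there is an injection $\sigma\colon[k]\to[k+1]$ with $x_{\sigma(j)}\sim y_j$ for all $j$. In that case the index missed by $\sigma$ is the only uncovered one.

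For $X\subseteq\cX$ and $Y\subseteq\cY$, a \emph{finder} on $X\times Y$ is a protocol that on every pair either gives up or outputs an uncovered index. Let $g\colon\{0,1\}^n\to\R$, and write $g(x)$ for $g(e(x))$. A finder \emph{serves} $g$ if it outputs an index on every critical pair $(x,y)\in X\times Y$ with $g(x)>g(y)$.

\begin{lemma}\label{lem:base}
Every variable and every constant is served by a finder on $\cX\times\cY$ of cost at most $2\log N$.
\end{lemma}
\begin{proof}
For constants and dummy variables there is nothing to prove. For the others, note that points are at odd distance from a line $\ell$, and lines are at even distance. Moving along an edge inside the ball of radius 9 around $\ell$ changes the distance by one and preserves $\dir_\ell$, unless the edge is incident to $\ell$. With this, Table~\ref{tab:regions} shows that:
\begin{itemize}
\item if the region of a positive variable contains a point, then it contains all lines through that point;
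\item if the region of a negative variable contains a line, then it contains all points on that line.
\end{itemize}

Let $(x,y)$ be critical. If a negative variable is 0 on $e(y)$, then its region contains a line of $y$, and hence also the point of $x$ on that line. So the variable is 0 on $e(x)$ too, and a finder that always gives up serves it.

If a positive variable is 1 on $e(x)$ and 0 on $e(y)$, then its region contains exactly one point $x_i$ and no line of $y$. So $i$ is uncovered. In the finder, Alice sends the index and value of her point in the region, if she has one, and Bob says whether it is uncovered.
\end{proof}

\subsection{Spread Sets Are Hard for Protocols.}\label{sec:hard}

Let $\Sigma$ be $P$ or $L$. A non-empty set $Z$ of strings over $\Sigma$ is \emph{$\Delta$-spread on} an index set $U$ if, for all $I\subseteq U$ and $\alpha\in\Sigma^I$, at most a $(\Delta/N)^{|I|}$ fraction of the strings $x\in Z$ have $x_I=\alpha$. We omit $U$ when it consists of all indices. Fix
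\[
K=k^5.
\]
We use the following consequence of Markov's inequality, due to Ehlich and Zeller and to Rivlin and Cheney.

\begin{fact}[see \cite{NS}]\label{fact:markov}
Suppose a real univariate polynomial takes values in $[b_1,b_2]$ at $0,1,\dots,m$, and its derivative has magnitude at least $\delta>0$ somewhere in $[0,m]$. Then its degree is at least $\sqrt{\delta m/(\delta+b_2-b_1)}$.
\end{fact}

\begin{lemma}\label{lem:hard}
Let $k/2\le m\le k$, and let $X\subseteq P^{m+1}$ and $Y\subseteq L^m$ be $2K$-spread. Let $\Pi$ be a protocol on $X\times Y$ with the following property: whenever an injection $\sigma\colon[m]\to[m+1]$ has $x_{\sigma(j)}\sim y_j$ for all $j$, the output $\Pi(x,y)$ is the index $i(\sigma)$ missed by $\sigma$. Then the cost of $\Pi$ exceeds $\frac14\sqrt k\log k$.
\end{lemma}
\begin{proof}
Let $\bx\in X$ and $\by\in Y$ be uniform and independent. Put $\kappa(p,\ell)=(N/D)\cdot\one[p\sim\ell]$ and $h=\kappa-1$.

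\begin{claim}\label{claim:mix}
For all $X'\subseteq X$, $Y'\subseteq Y$, $I\subseteq[m]$ and injections $\sigma$,
\[
\Big|\E\Big[\one_{X'}(\bx)\one_{Y'}(\by)\prod_{j\in I}h(\bx_{\sigma(j)},\by_j)\Big]\Big|\le k^{-2|I|}.
\]
\end{claim}
\begin{proof}
For $\alpha\in P^I$, let $u(\alpha)$ be $N^{|I|}$ times the probability that $\bx\in X'$ and $\bx_{\sigma(j)}=\alpha_j$ for all $j\in I$. For $\beta\in L^I$, let $v(\beta)$ be $N^{|I|}$ times the probability that $\by\in Y'$ and $\by_I=\beta$. Both functions take values in $[0,(2K)^{|I|}]$ and have mean at most 1. So under the uniform probability measure, $\|u\|_2,\|v\|_2\le(2K)^{|I|/2}$.

The expectation in the claim equals $\langle u,H^{\otimes I}v\rangle$, where $H$ is the operator with matrix $h/N$. By Fact~\ref{fact:graph}, $H$ has norm at most $2/\sqrt D$. The expectation therefore has magnitude at most $(4K/\sqrt D)^{|I|}$, and $4K/\sqrt D=O(k^{-2.5})$.
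\end{proof}

Expanding $\kappa=1+h$ and applying the claim with $X'=X$ and $Y'=Y$, we get for every $\sigma$ and every $J\subseteq[m]$ that
\begin{equation}\label{eq:mass}
\E\Big[\prod_{j\notin J}\kappa(\bx_{\sigma(j)},\by_j)\Big]=1\pm\big((1+k^{-2})^m-1\big)=1\pm o(1).
\end{equation}
Now let $\bs$ be an independent uniformly random injection, and define
\[
\mu(J)=\E\Big[\one\big[\Pi(\bx,\by)=i(\bs)\big]\prod_{j\notin J}\kappa(\bx_{\bs(j)},\by_j)\Big].
\]
By (\ref{eq:mass}), $0\le\mu(J)\le1+o(1)$ for all $J$. When $J=\emptyset$, the indicator is 1 whenever the product is non-zero, so $\mu(\emptyset)=1\pm o(1)$. When $J=\{j\}$, condition on $\bx$, $\by$ and the values of $\bs$ outside $j$. This fixes the product and the output of $\Pi$, while $i(\bs)$ is uniform over the two unused indices. Hence $\mu(\{j\})\le1/2+o(1)$.

Suppose for contradiction that $\Pi$ has cost at most $\frac14\sqrt k\log k$. Then it partitions $X\times Y$ into at most $k^{\sqrt k/4}$ rectangles, on each of which its output is constant. Expanding again,
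\[
\mu(J)=\sum_{I\subseteq[m]}\gamma_I\prod_{j\in I}\big(1-\one[j\in J]\big),\qquad\text{where}\quad
\gamma_I=\E\Big[\one\big[\Pi(\bx,\by)=i(\bs)\big]\prod_{j\in I}h(\bx_{\bs(j)},\by_j)\Big].
\]
Applying Claim~\ref{claim:mix} to each rectangle gives $|\gamma_I|\le k^{\sqrt k/4}k^{-2|I|}$. Let $d=\lfloor\sqrt m/2\rfloor$, so that $d+1>0.35\sqrt k$. The terms with $|I|>d$ have total magnitude at most
\[
k^{\sqrt k/4}\sum_{s>d}m^sk^{-2s}\le2k^{\sqrt k/4-(d+1)}=o(1).
\]

Drop these terms, and average over all sets $J$ of a given size. By symmetrization \cite{MP}, the result is a univariate polynomial in $|J|$ of degree at most $d$. It takes values in $[-o(1),1+o(1)]$ at $0,1,\dots,m$, and it decreases by at least $1/2-o(1)$ between 0 and 1. Fact~\ref{fact:markov} gives $d\ge(1-o(1))\sqrt{m/3}$, which contradicts $d\le\sqrt m/2$.
\end{proof}

\subsection{A Strategy for Revealing Coordinates.}\label{sec:strategy}

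This subsection concerns a single player, whose alphabet $\Sigma$ is $P$ or $L$.

\begin{lemma}\label{lem:partition}
Let $Z\subseteq\Sigma^U$ be non-empty, and let $\varphi\colon Z\to\R$. There are a partition $Z=Z_1\cup\dots\cup Z_t$, index sets $I_j\subseteq U$, and non-empty \emph{witness sets} $W_j\subseteq Z$ such that:
\begin{enumerate}
\item[(a)] all strings in $Z_j\cup W_j$ agree on $I_j$;
\item[(b)] $W_j$ is $2K$-spread on $U\setminus I_j$;
\item[(c)] $\varphi(x')\ge\varphi(x)$ for all $x'\in W_j$ and $x\in Z_j$;
\item[(d)] $\sum_j(K/N)^{|I_j|}\le2(1+\ln|Z|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $R_j=Z\setminus(Z_1\cup\dots\cup Z_{j-1})$ is non-empty. Let $I_j$ be inclusion-maximal among the index sets for which some set $V=\{x\in R_j:x_{I_j}=\alpha\}$ has $|V|\ge(K/N)^{|I_j|}|R_j|$. The empty index set qualifies, so $I_j$ exists. By maximality, $V$ is $K$-spread on $U\setminus I_j$.

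Sort $V$ in increasing order of $\varphi$. Let $Z_j$ consist of its first $\lceil|V|/2\rceil$ elements, and $W_j$ of its last $\lceil|V|/2\rceil$ elements. Properties (a), (b) and (c) are immediate. For (d), note that
\[
(K/N)^{|I_j|}\le\frac{2|Z_j|}{|R_j|}\le2\sum_{i=|R_{j+1}|+1}^{|R_j|}\frac1i,
\]
and sum over $j$.
\end{proof}

Fix $m\le k+1$, a set $Z\subseteq\Sigma^m$, and a function $\varphi\colon Z\to\R$. The \emph{$(Z,\varphi)$-strategy} of a player holding $x\in Z$ is as follows. She keeps a set of \emph{revealed} indices, initially empty. She also keeps a \emph{current set}, initially $Z$, which contains $x$ and whose members agree with $x$ on the revealed indices.
\begin{itemize}
\item In a \emph{round}, she applies Lemma~\ref{lem:partition} to the current set, viewed as a set of strings on the unrevealed indices. (One partition is fixed in advance for each such set.) She replaces the current set by the part $Z_j$ containing $x$ and reveals the indices in $I_j$. We say that these indices are \emph{volunteered}, and we call $W_j$ her \emph{witness}.
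\item She plays one round at the start. After that she answers \emph{requests}. On a request for an unrevealed index $i$, she reveals $i$, keeps only the strings of the current set that agree with $x$ at $i$, and plays a round. A request for a revealed index is ignored.
\end{itemize}
At the start and after each request, her latest witness $W\subseteq Z$ has the following property:
\begin{equation}\label{eq:witness}
\begin{gathered}
\text{$W$ is $2K$-spread on the unrevealed indices, and every $x'\in W$}\\
\text{agrees with $x$ on the revealed indices and has $\varphi(x')\ge\varphi(x)$.}
\end{gathered}
\end{equation}

Let $w=\lfloor\sqrt k/10^5\rfloor$. Call $x\in Z$ \emph{wasteful} if, for some $s\ge0$, some sequence of $s$ requests leads her to volunteer more than $w+s/2$ indices in total.

\begin{lemma}\label{lem:waste}
At most $k^{-4w}N^m$ strings are wasteful.
\end{lemma}
\begin{proof}
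Let $\Lambda=2(1+(k+1)\ln N)$, so that $\Lambda\le k^{1.1}$. Fix a sequence of $s$ requests. At every stage, the current sets of the different strings form a partition of $Z$ into classes. The members of a class $V$ have the same number $\rho$ of revealed indices and the same number $\nu$ of volunteered ones, and $|V|\le N^{m-\rho}$. Give $V$ the weight $K^\nu N^{-\rho}$.

Before the first round, the total weight is 1. Revealing a requested index splits a class into at most $N$ classes, each with $1/N$ times its weight, so it does not increase the total. By Lemma~\ref{lem:partition}(d), a round multiplies the total by at most $\Lambda$. The final total is therefore at most $\Lambda^{s+1}$.

The size of a class is at most $N^mK^{-\nu}$ times its weight. So the classes with $\nu>w+s/2$ together contain at most $N^mK^{-w-s/2}\Lambda^{s+1}$ strings. Summing over $s$ and over all $m^s$ sequences, the fraction of $\Sigma^m$ that is wasteful is at most
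\[
\Lambda K^{-w}\sum_{s\ge0}\Big(\frac{m\Lambda}{\sqrt K}\Big)^s\le2\Lambda K^{-w}\le k^{-4w}.\qedhere
\]
\end{proof}

\subsection{The Key Induction Lemma.}\label{sec:key}

Let $c=\lfloor20w\log N\rfloor$. Since $\log N\le451\log k$, we have
\begin{equation}\label{eq:c}
2c\le\tfrac14\sqrt k\log k.
\end{equation}

\begin{lemma}\label{lem:key}
Let $X\subseteq\cX$, $Y\subseteq\cY$ and $g\colon\{0,1\}^n\to\R$. Suppose $g$ is served by a finder on $X\times Y$ of cost at most $2c$. Then there are $X'\subseteq X$ and $Y'\subseteq Y$ with
\[
|X\setminus X'|\le k^{-4w}N^{k+1}\qquad\text{and}\qquad|Y\setminus Y'|\le k^{-4w}N^k
\]
such that $g$ is served by a finder on $X'\times Y'$ of cost at most $c$.
\end{lemma}
\begin{proof}
Alice uses the $(X,g)$-strategy and Bob uses the $(Y,-g)$-strategy. Let $X'$ and $Y'$ be the sets of their inputs that are not wasteful. Lemma~\ref{lem:waste} gives the two size bounds.

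In the new protocol, a player who reveals an index sends both the index and its value. Each player plays the initial round. They then repeat the first applicable step below, always choosing the least possible index.
\begin{enumerate}
\item Suppose some revealed point $x_i$ lies on no revealed line. If $x_i$ lies on no line of $y$, then Bob says so and the output is $i$. Otherwise $x_i\sim y_j$ for an unrevealed $j$, and Bob acts as on a request for $j$.
\item Suppose some revealed line $y_j$ carries no revealed point. If it carries no point of $x$, then Alice says so and they give up. Otherwise $x_i\sim y_j$ for an unrevealed $i$, and Alice acts as on a request for $i$.
\item If neither step applies, the players are \emph{stuck} and give up.
\end{enumerate}
Any output is an uncovered index, so this is a finder.

\emph{The cost.} At any time, let $\nu_A,\nu_B$ be the numbers of indices volunteered by the two players, and let $s_A,s_B$ be the numbers of requests they have answered. A point revealed on request already lies on a revealed line. So every request to Bob is caused by a volunteered point, and each such point causes at most one request. Thus $s_B\le\nu_A$, and symmetrically $s_A\le\nu_B$. As neither input is wasteful,
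\[
\nu_A+\nu_B\le2w+\frac{s_A+s_B}2\le2w+\frac{\nu_A+\nu_B}2.
\]
Hence $\nu_A+\nu_B\le4w$, and at most $8w$ indices are ever revealed. Each takes at most $2\log N$ bits, including $O(1)$ control bits. The cost is at most $16w\log N+O(1)\le c$.

\emph{The protocol serves $g$.} Let $(x,y)\in X'\times Y'$ be critical with $g(x)>g(y)$. Every line of $y$ carries a point of $x$, so the players never give up in step 2. It remains to show that they do not get stuck.

Suppose they do. By separation, incidence is then a bijection between the revealed points and the revealed lines. So Bob has $m$ unrevealed indices and Alice has $m+1$, for some $m\ge k-4w\ge k/2$. Let $W_A\subseteq X$ and $W_B\subseteq Y$ be their latest witnesses. By (\ref{eq:witness}), every $(x',y')\in W_A\times W_B$ agrees with $(x,y)$ on the revealed indices and satisfies
\[
g(x')\ge g(x)>g(y)\ge g(y').
\]
Suppose an injection matches each unrevealed line of $y'$ to an unrevealed point of $x'$ lying on it. Then $(x',y')$ is critical, and its only uncovered index is the unrevealed index that the injection misses. The given finder of cost at most $2c$ outputs this index.

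Deleting the revealed coordinates turns $W_A$ and $W_B$ into $2K$-spread subsets of $P^{m+1}$ and $L^m$. On these sets the given finder has the property in Lemma~\ref{lem:hard}. This contradicts (\ref{eq:c}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}.}\label{sec:finish}

Part (i) is Lemma~\ref{lem:fmono}. For part (ii), note that $w=\Theta(n^{1/940})$, so
\begin{equation}\label{eq:size}
2^{n^{1/1000}}\le k^w.
\end{equation}
We prove (\ref{eq:adv}) for every monotone real circuit $F$ with at most $k^{3w}$ gates.

We process the gates in topological order. We maintain sets $X\subseteq\cX$ and $Y\subseteq\cY$ such that every input node and every processed gate is served by a finder on $X\times Y$ of cost at most $c$. By Lemma~\ref{lem:base}, we may start with $X=\cX$ and $Y=\cY$.

Let $g$ be the next gate, with children $g_1$ and $g_2$. By monotonicity, $g(x)>g(y)$ implies $g_1(x)>g_1(y)$ or $g_2(x)>g_2(y)$. So we can serve $g$ at cost $2c$ by running the finder for $g_1$ and then, if it gives up, the finder for $g_2$. Apply Lemma~\ref{lem:key}, and replace $X,Y$ by $X',Y'$. The earlier finders remain valid on the smaller sets.

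At the end, $|\cX\setminus X|\le k^{-w}N^{k+1}$ and $|\cY\setminus Y|\le k^{-w}N^k$. Let
\[
X_1=\{x\in X:F(x)=1\}\qquad\text{and}\qquad Y_0=\{y\in Y:F(y)=0\}.
\]
If $|X_1|\ge N^{k+1}/K$ and $|Y_0|\ge N^k/K$, then both sets are $K$-spread. The finder for the output of $F$ then contradicts Lemma~\ref{lem:hard} with $m=k$. So one of these two inequalities fails. By (\ref{eq:half}), one of the two probabilities in (\ref{eq:adv}) is therefore at most
\[
2\big(K^{-1}+k^{-w}\big)\le3k^{-5}\le n^{-1/100}.
\]
The other is at most 1, and the theorem follows.\qed

\section{Monotone Polynomials: Proof of Theorem~\ref{thm:cubic}.}\label{sec:cubic}

For part (i), write $q(z)=c_0+\sum_uc_uz_u+\sum_{\{u,v\}}c_{uv}z_uz_v$ on $\{0,1\}^n$. For each $c_{uv}<0$, substitute
\[
c_{uv}z_uz_v=|c_{uv}|\,(z_u\vee z_v)-|c_{uv}|\,(z_u+z_v).
\]
The coefficient of $z_u$ becomes $c_u+\sum_v\min(c_{uv},0)$. This is the least possible change in $q$ when $z_u$ goes from 0 to 1, so it is non-negative. Thus $q-c_0$ is a non-negative combination of $O(n^2)$ functions of the forms $z_u$, $z_u\wedge z_v$ and $z_u\vee z_v$. Part (i) now follows from the theorem of Beimel and Weinreb \cite{BW}.

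For part (ii), let $|z|=\sum_uz_u$, and let $r$ be the multilinear polynomial that agrees on $\{0,1\}^n$ with
\[
Q(z)-\omega\,(n-|z|)\,\Psi(z)+\omega^3\,|z|\,\Phi(z).
\]
It has degree at most three and integer coefficients of magnitude $\poly(n)$. Let $z'$ be obtained from $z\in\{0,1\}^n$ by changing one variable from 0 to 1. We check that $r(z')\ge r(z)$.
\begin{itemize}
\item If $\Phi(z')\ge1$, then the third term grows by at least $\omega^3\Phi(z')\ge64n^3$, because $\Phi(z')\ge\Phi(z)$. The first two terms change by at most $2n+2\omega n^2\le10n^3$.
\item If $\Phi(z')=0$ and $z$ is not valid, then $\Phi(z)=0$. On both inputs $\Psi$ counts violated clauses, so $\Psi(z)\ge1$ and $\Psi(z')\le\Psi(z)$. The second term grows by at least $\omega\Psi(z)\ge4n$, while $Q$ changes by at most $2n$.
\item Otherwise $z$ and $z'$ are both valid. Then $r=Q$ on both, and Lemma~\ref{lem:Qmono} applies.
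\end{itemize}
So every partial derivative of $r$ is a multilinear polynomial that is non-negative on $\{0,1\}^n$, and hence on $[0,1]^n$.

By Lemma~\ref{lem:count}, $r=k+1$ on the support of $\yes$ and $r=k$ on the support of $\no$. A circuit computing $\one[r(z)\ge k+1]$ thus violates (\ref{eq:adv}), and Theorem~\ref{thm:main} gives the lower bound.\qed

\section{Strengthening the Mikulincer--Reichman Result: Proof of Theorem~\ref{thm:nets}.}\label{sec:nets}

For part (i), we use the identity
\[
24\,\alpha\beta\gamma=(\alpha+\beta+\gamma)^3-(\alpha+\beta-\gamma)^3-(\alpha-\beta+\gamma)^3+(\alpha-\beta-\gamma)^3,
\]
where each of $\alpha,\beta,\gamma$ is a variable or the constant 1. It expresses $r$ as a combination, with coefficients of magnitude $\poly(n)$, of $O(n^3)$ cubes of affine forms. These forms take values in $[-3,3]$ on $[0,1]^n$. On that interval, $t^3$ is within $\delta$ of a step function with $O(1/\delta)$ steps, which is an affine combination of $O(1/\delta)$ threshold neurons. Taking $\delta=\varepsilon/\poly(n)$ gives the required network.

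For part (ii), suppose a monotone network with $s\le2^{n^{1/1000}}$ neurons has error less than $1/2$ on $\{0,1\}^n$. Each neuron has at most $s+n$ inputs, so it can be computed by $O(s+n)$ monotone real gates. Add a final gate that compares the output with $k+1/2$. By (\ref{eq:size}), the resulting monotone real circuit has at most $k^{3w}$ gates. It outputs 1 on the support of $\yes$ and 0 on the support of $\no$, which contradicts the bound proved in Section~\ref{sec:finish}.\qed

\end{document}
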